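# Discreteness and rationality of jumping numbers in mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the jumping numbers of mixed characteristic test ideals are rational and have no accumulation point. This holds for every ideal on every log ℚ-Gorenstein pair of finite type over a complete discrete valuation ring with perfect residue field. In particular, the plus-pure threshold of every polynomial over $\mathbb Z_p$ is rational.

## 1. Introduction

Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field. Let $X$ be a normal integral flat $V$-scheme of finite type, $\Delta$ a ℚ-divisor with $K_X+\Delta$ ℚ-Cartier, and $\mathfrak a\ne0$ an ideal sheaf.

Building on [MS, HLS], Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek [B+2] constructed coherent test ideals $\tau(\mathcal O_X,\Delta,\mathfrak a^t)$ for $t\in\mathbb Q_{\ge0}$. A real number $c>0$ is a *jumping number* if the ideals with exponents $t$ and $t'$ differ whenever $t<c<t'$.

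**Theorem A.** *There is an unbounded sequence of rational numbers $0=t_0<t_1<\cdots$ such that $\tau(\mathcal O_X,\Delta,\mathfrak a^t)$ is constant for $t\in[t_i,t_{i+1})$. In particular, the jumping numbers are rational and have no accumulation point.*

For a complete regular local ring $(S,\mathfrak n)$ and $0\ne f\in\mathfrak n$, the *plus-pure threshold* [C+1] is
$$\operatorname{ppt}(f)=\sup\{t\in\mathbb Q_{\ge0}: f^t\notin\mathfrak nS^+\},$$
where $S^+$ is the absolute integral closure.

**Corollary B.** *Let $x$ be a closed point of the special fibre at which $X$ is regular, and let $0\neq f\in\mathfrak m_x\subset\mathcal O_{X,x}$. Then the plus-pure threshold of $f$ in $\widehat{\mathcal O}_{X,x}$ is rational.*

This covers every polynomial in the maximal ideal of $V[[x_1,\dots,x_n]]$. By Weierstrass preparation it covers every power series when $n=1$. We make no claim about arbitrary power series in more variables.

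### Previous results

In characteristic zero, discreteness and rationality follow from a log resolution [ELSV]. In characteristic $p$ they are due to Blickle–Mustață–Smith [BMS] on smooth varieties and to [BSTZ, STZ] on singular ones. Rationality can fail there without a ℚ-Gorenstein hypothesis [Aj].

For the mixed characteristic problem, compare [HLS, Conjecture 8.4]. The best results I know are the following.

- Test ideals are unchanged by a small increase of the exponent [B+2].
- Yoshikawa [Yo] proved that the perfectoid pure threshold of the element $f=p$ in a regular local ring is rational. Takamatsu–Yoshikawa [TY] proved the same for lifts of rational double points.
- Thresholds of particular families were computed or bounded in [C+1, Be+, Ya]. A general theory of perfectoid pure thresholds is developed in [C+2].

I know of no earlier general theorem on either discreteness or rationality. The characteristic $p$ proof of rationality uses that $p$ times a jumping number is again a jumping number. This is false in mixed characteristic [Be+].

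### Method

Àlvarez Montaner and Lyubeznik [AL] observed that the Frobenius roots of the powers $f^{p^e-1}$ are generated in degrees bounded independently of $e$. Thus information from all Frobenius levels fits into one finite-dimensional space, where chains must stop.

We use this idea in dual form. There are two obstacles: Frobenius exists only modulo $p$, and a bounded-degree piece is now a $V$-module of infinite length.

Suppose a cohomology class jumps at an irrational number $c$. Proposition 4.1 shows that within distance about $p^{-e}$ of $c$, the class is killed by a power of $p$ with exponent $O(p^{-e})$. This is small enough to apply Frobenius $e-O(1)$ times. The degree bound (Lemma 3.4) moves the resulting classes, for many different $e$, into one module. That module has bounded length by Propositions 4.1 and 4.2, and this gives a contradiction.

The sheaves we use are a concrete substitute for the Bhatt–Lurie Riemann–Hilbert functor used in [Bh, B+2], and Proposition 3.3 is modelled on [B+2, Theorem C]. The toric computations in §4 follow Faltings' method.

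**Notation.** Put $\Lambda=\mathbb Z[1/p]$. The letter $q$ always denotes a power of $p$. Let $\overline V$ be the absolute integral closure of $V$, with maximal ideal $\overline{\mathfrak m}$. Fix compatible roots $p^s\in\overline V$ for $s\in\Lambda_{\ge 0}$.

## 2. Results used

**(P) Perfectoid rings** [BS]. Perfectoid rings are reduced and are stable under completed tensor products over a perfectoid ring. If a perfectoid ring $P$ contains compatible roots of $p$ and $qs\le1$, the $q$-th power map $P/p^s\to P/p^{qs}$ is bijective. The $p$-completion of an absolutely integrally closed domain is perfectoid. Moreover:

- Perfectoid rings form a basis for the arc topology on $p$-adic formal schemes, and $R\Gamma_{\rm arc}(\operatorname{Spf}P,\mathcal O)=P$ [BS, §8.2].
- Every perfectoid ring has a $p$-completely faithfully flat perfectoid extension that is absolutely integrally closed [BS, Theorem 7.14].
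- A finite algebra over a perfectoid ring has a universal map to a perfectoid ring, its perfectoidization [BS, Corollary 8.14, Theorem 10.11]. The two therefore have the same arc cohomology.

**(V) Bhatt's vanishing theorem** [Bh; B+1, §3]. If $X$ is integral and projective over $V$ and $N$ is an ample ℚ-divisor, then
$$H^i_{(p)}\bigl(R\Gamma(X^+,\mathcal O(-N))\bigr)=0\qquad(i<\dim X).$$

**(S) The direct summand theorem** [An]. A regular ring is a direct summand of each of its finite extensions.

**(J) De Jong's theorem** [dJ, 6.4–6.5]. Let $Z$ be integral, proper and flat over a finite extension $V'$ of $V$. Let $Z_0\subsetneq Z$ be closed and contain the special fibre. Then there is an alteration $Y\to Z$, with $Y$ regular and projective over a finite extension $V_1$ of $V'$, that is covered by *charts*.

Here a chart is an affine open $\operatorname{Spec}S$ that is étale over
$$S^\square=V_1[T_1,\dots,T_u,T_{u+1}^{\pm1},\dots,T_e^{\pm1}]/(T_1\cdots T_r-\varpi),\qquad 1\le r\le u\le e,$$
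where $\varpi$ is a uniformizer, and on which the preimage of $Z_0$ is the set $\{T_1\cdots T_u=0\}$. We shrink charts so that each $\{T_i=0\}$ is irreducible or empty.

The facts we need about test ideals are recalled in §6.

## 3. Fractional ideals in the arc topology

In §§3–5, $X$ is normal, integral, projective and flat over $V$, of dimension $n+1$.

Choose a finite surjection $\pi:X\to\mathbf P=\mathbf P^n_V$. Choose an effective divisor $G_0\subset\mathbf P$ that contains the special fibre and the coordinate hyperplanes, and outside which $\pi$ is étale. Put $G=\pi^*G_0$. We can arrange that $G$ contains any prescribed proper closed subset of $X$.

A *boundary divisor* is a $\Lambda$-linear combination of Cartier divisors supported on $G$. An example is $\Pi=\operatorname{div}(p)$. For an $X$-scheme $Z$ and an arc sheaf $\mathcal F$, we write $H^i(Z,\mathcal F)$ for the arc cohomology of the $p$-completion of $Z$.

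Let $N$ be a boundary divisor with $qN$ Cartier. Call a perfectoid ring $P$ over $X$ *rooted* if $G$ and $qN$ have equations $g\in P$ and $h\in P[1/g]^\times$, and $p,g,h$ have compatible $p$-power roots. Rooted rings form a basis by (P). For such $P$ put
$$\mathcal I_N(P)=\bigcup_{\epsilon\in\Lambda_{>0}}h^{1/q}g^\epsilon P\subset P[1/g].$$

Since $P$ is reduced, an element killed by a power of $g$ is killed by every $g^\epsilon$. Hence
$$\mathcal I_N(P)\cong\varinjlim\bigl(P\xrightarrow{g^{1-1/p}}P\xrightarrow{g^{1/p-1/p^2}}\cdots\bigr).\tag{3.1}$$
By (P), this is an acyclic sheaf on perfectoid $P$-algebras, and it commutes with base change. Different choices of equations and roots differ arc-locally by units, so they give the same subsheaf of $\mathcal O[1/g]$ (compare [C+2, §2]). Thus $\mathcal I_N$ is a well-defined arc sheaf on $X$. It restricts to zero on $G$.

For $s\in\Lambda_{>0}$ put
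$$\mathcal F_{N,s}=\mathcal I_N/\mathcal I_{N+s\Pi},\qquad H(N,s)=H^n(X,\mathcal F_{N,s}).$$
There are natural maps $H(N',s')\to H(N,s)$ for $N'\ge N$ and $s'\ge s$. We say that a class *dies* in $H(N,s)$ if its image there is zero.

If $A$ is a Cartier boundary divisor, then $\mathcal F_{N-A,s}=\mathcal F_{N,s}\otimes\mathcal O(A)$. By (P) and (3.1), taking $q$-th powers gives additive isomorphisms
$$H(N,s)\xrightarrow{\ \sim\ }H(qN,qs)\qquad(qs\le1),\tag{3.2}$$
which commute with the natural maps.

**Lemma 3.1.** *The sheaf $\mathcal F=\mathcal F_{N,s}$ is acyclic on every perfectoid ring $P$ over $X$. For every map $P\to Q$ of such rings, $\mathcal F(Q)=\mathcal F(P)\otimes_PQ$.*

*Proof.* For rooted $P$ this follows from (3.1). In general choose a $p$-completely faithfully flat map $P\to P'$ with $P'$ rooted. It is an arc cover whose Čech nerve consists of rooted rings. Thus $\mathcal F(P')$ carries a descent datum along $P/p^j\to P'/p^j$, for any integer $j\ge s$. Faithfully flat descent gives acyclicity and $\mathcal F(P)\otimes_PP'=\mathcal F(P')$. The statement for $Q$ can then be checked over $Q\widehat\otimes_PP'$. ∎

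**Lemma 3.2.** *Let $Y\to Z$ be a proper or integral map of quasi-compact separated $X$-schemes, and let $Y^{[a]}$ be the $(a+1)$-fold fibre product over $Z$. Let $\mathcal F$ be a bounded complex of sheaves of the form $\mathcal F_{N,s}$.*

1. *If the map is surjective off $G$, there is a spectral sequence $H^i(Y^{[a]},\mathcal F)\Rightarrow H^{a+i}(Z,\mathcal F)$.*
2. *If it is an isomorphism off $G$, it induces an isomorphism on cohomology.*
3. *Suppose it is integral, a profinite group $\Sigma$ acts on $Y$ over $Z$, and it is a $\Sigma$-torsor off $G$. Then $Y^{[a]}$ may be replaced by $Y\times\Sigma^a$ in (1). If moreover the completion of $Y$ is $\operatorname{Spf}P$ with $P$ perfectoid, then $H^*(Z,\mathcal F)=H^*(\Sigma,\mathcal F(P))$, with discrete coefficients.*

*Proof.* (1) By the valuative criterion, $Y\sqcup(Z\times_XG)\to Z$ is an arc cover. The terms of its Čech nerve that lie over $G$ have no cohomology.

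(2) By (1), a closed immersion that is surjective off $G$ preserves cohomology, because its nerve is constant. Apply this to the diagonals $Y\to Y^{[a]}$ and use (1) again.

(3) Apply (2) to $Y\times\Sigma^a\to Y^{[a]}$. By Lemma 3.1, the value of $\mathcal F$ on the perfectoid ring of continuous maps $\Sigma^a\to P$ consists of the locally constant maps $\Sigma^a\to\mathcal F(P)$. ∎

Put $H^+(N,s)=H^n(X^+,\mathcal F_{N,s})$. Small affine opens of $X^+$ have rooted completions, so
$$H^i(X^+,\mathcal F_{N,s})=\varinjlim_{\epsilon\to0^+}H^i_{\rm Zar}\bigl(X^+,\mathcal O(-N-\epsilon G)/p^s\bigr).\tag{3.3}$$

**Proposition 3.3.** *Let $N$ be an ample boundary divisor.*

1. *$H^i(X,\mathcal F_{N,s})=0$ for $i<n$, and $H(N,s)\to H^+(N,s)$ is injective.*
2. *Let $\delta\in\Lambda$ with $0<\delta<s$. A class in $H(N,s)$ dies in $H(N,s-\delta)$ if and only if its image in $H^+(N,s)$ is killed by $p^\delta$.*

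*Proof.* (1) Write $\mathcal F=\mathcal F_{N,s}$. By (V) and (3.3), $H^i(X^+,\mathcal F)=0$ for $i<n$.

Let $\mathbf P_\infty$ be obtained from $\mathbf P$ by extending scalars to $\overline V$ and adjoining all $p$-power roots of the coordinates. It is a limit of projective spaces $\mathbf P_j$ over finite extensions $V_j$ of $V$. Off $G_0$ it is a torsor over $\mathbf P$ under a profinite group $\Sigma$. Put
$$X_\infty=X\times_{\mathbf P}\mathbf P_\infty,\qquad X'=X\times_{\mathbf P}\mathbf P^+.$$

The $\deg\pi$ maps $\mathbf P^+\to X$ over $\mathbf P$ give a finite map $\bigsqcup X^+\to X'$, which is an isomorphism off $G$. Therefore
$$H^i(X',\mathcal F)=\bigoplus H^i(X^+,\mathcal F).$$

We claim that $H^i(X_\infty,\mathcal F)\to H^i(X',\mathcal F)$ is injective. Let $U$ be an affine open in a standard chart of $\mathbf P$. Its preimages in $\mathbf P_\infty$ and $\mathbf P^+$ have perfectoid completed coordinate rings $P_U$ and $P_U'$. Let $Q_U$ be the perfectoidization of its preimage in $X_\infty$. By the universal property, the perfectoidization of its preimage in $X'$ is $Q_U\widehat\otimes_{P_U}P'_U$.

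By Lemma 3.1, the modules $\mathcal F(Q_U)$ form a quasi-coherent sheaf $\mathcal E$ on $\mathbf P_\infty$, and the map in the claim is induced by
$$\mathcal E\longrightarrow\mathcal E\otimes_{\mathcal O_{\mathbf P_\infty}}\mathcal O_{\mathbf P^+}=\varinjlim_{j,Y}\ \mathcal E\otimes_{\mathcal O_{\mathbf P_j}}\mathcal O_Y.$$
Here $Y$ runs over the finite covers of $\mathbf P_j$ dominated by $\mathbf P^+$. Each map $\mathcal O_{\mathbf P_j}\to\mathcal O_Y$ splits: apply (S) to the section rings and take the degree zero part of a splitting. This proves the claim.

It follows that $H^i(X_\infty,\mathcal F)=0$ for $i<n$. The same holds on $X_\infty\times\Sigma^a$, whose cohomology consists of locally constant functions with values in that of $X_\infty$. Lemma 3.2(3) now gives the vanishing on $X$, together with injections
$$H(N,s)\hookrightarrow H^n(X_\infty,\mathcal F)\hookrightarrow\bigoplus H^+(N,s).$$
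All the copies of $X^+$ are isomorphic over $X$, so all components of this map have the same kernel. This proves (1).

(2) On $X^+$, multiplication by $p^\delta$ factors as
$$\mathcal F_{N,s}\to\mathcal F_{N,s-\delta}\hookrightarrow\mathcal F_{N,s}.$$
The second map has cokernel $\mathcal F_{N,\delta}$, so it is injective on $H^n$. Now use (1). ∎

The next lemma is our version of the degree bound of [AL].

**Lemma 3.4.** *Let $A$ be a globally generated Cartier boundary divisor, and suppose that $N-jA$ is ample for $0\le j\le n+1$. If $0\ne\xi\in H(N,s)$, then $y\xi\neq0$ in $H(N-A,s)$ for some $y\in H^0(X,\mathcal O(A))$.*

*Proof.* Generating sections $y_1,\dots,y_l$ give a locally split exact Koszul complex
$$0\to\mathcal F_{N,s}\to\mathcal F_{N-A,s}^{\oplus l}\to\mathcal F_{N-2A,s}^{\oplus\binom l2}\to\cdots.$$
Its first map is injective on $H^n$, because $H^{n+1-j}(X,\mathcal F_{N-jA,s})=0$ for all $j\ge2$ by Proposition 3.3. ∎

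## 4. Two estimates

**Proposition 4.1.** *There are an integer $C\geq1$ and a finite set $\mathcal V$ of additive maps from boundary divisors to $\Lambda$, integral on Cartier divisors and nonnegative on effective ones, with the following property.*

*Call $N\le N'$ **$q$-close** if $\lfloor qv(N)\rfloor=\lfloor qv(N')\rfloor$ for all $v\in\mathcal V$. Suppose that $N\le N'$ are $q$-close, $N'$ is ample, and $s>C/q$. Then every class in $H(N',s)$ that dies in $H(N,s)$ also dies in $H(N',s-C/q)$.*

**Proposition 4.2.** *If $N$ is ample and $\sigma\in\Lambda\cap(0,1)$, the image of $H(N,1)\to H(N,\sigma)$ has finite length over $V$.*

### Reduction to charts

Let $Z$ be a proper $X$-scheme. Apply (J) to those reduced irreducible components of $Z$ that do not map into $G$, taking for $Z_0$ the preimage of $G$. Let $Y$ be the disjoint union of the alterations. For a complex as in Lemma 3.2 that lies in degrees $\ge-1$, we get:

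$(*)$ $H^i(Z)$ has a filtration with at most $i+2$ steps, whose pieces are subquotients of $H^i(Y)$ and of the groups $H^{i-a}(Y^{[a]})$ with $a\ge1$.

The same holds after base change to $\overline V$. Each $Y^{[a]}$ is again a proper $X$-scheme. So induction on $i$, for all $Z$ simultaneously, reduces our estimates to the schemes $Y$.

Fix a chart $\operatorname{Spec}S$ of $Y$. Let $S^\square_\infty$ be obtained from $S^\square\otimes_{V_1}\overline V$ by adjoining compatible roots $T_i^{1/q}$, subject to $(T_1\cdots T_r)^{1/q}=\varpi^{1/q}$. It is free over $\overline V$ on the monomials $T^w$ with
$$w\in\Lambda^e,\qquad w_1,\dots,w_u\ge0,\qquad \min(w_1,\dots,w_r)=0.$$

The ring $S_\infty=S\otimes_{S^\square}S_\infty^\square$ has perfectoid completion. Off $G$ it is a torsor over $S$ under a group $\Sigma$. This group is an extension of the absolute Galois group of $V_1[1/p]$ by $\Sigma_0\cong\mathbb Z_p(1)^{e-1}$. The subgroup $\Sigma_0$ multiplies monomials by roots of unity.

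For $\alpha\in\Lambda^u$ put
$$M_\alpha=\bigcup_{\epsilon>0}T^\alpha(T_1\cdots T_u)^\epsilon S_\infty .$$
Let $\alpha_i$ be the order along $\{T_i=0\}$ of the pullback of $N$, with $\alpha_i=0$ if this set is empty. Lemma 3.2(3) gives
$$H^*(S,\mathcal F_{N,s})=H^*(\Sigma,M_\alpha/p^s),\qquad H^*(S\otimes_{V_1}\overline V,\mathcal F_{N,s})=H^*(\Sigma_0,M_\alpha/p^s).\tag{4.1}$$
Decompositions by characters of $\Sigma_0$ are $S^\square$-linear, so they pass to $S$ by flat base change.

### Proof of Proposition 4.1

Let $\mathcal C$ be the cone of $\mathcal F_{N',s}\to\mathcal F_{N,s}$. We prove the following claim.

*For each proper $X$-scheme $Z$ and each $i$, there are $C$ and $\mathcal V$, independent of $N,N',s,q$, such that $p^{C/q}$ kills $H^i(Z\otimes_V\overline V,\mathcal C)$ whenever $N\le N'$ are $q$-close.*

By $(*)$ it suffices to treat a connected $Y$ as in (J). Let $\mathcal V$ consist of the orders of vanishing along the components of the preimage of $G$. By Lemma 3.2(2), we may replace $Y\otimes_V\overline V$ by the disjoint union of the schemes $Y\otimes_{V_1}\overline V$ over the embeddings of $V_1$. A finite Zariski cover then reduces us to a chart.

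Let $\alpha\le\alpha'$ be the orders of $N\le N'$. As in (4.1), we must bound the $\Sigma_0$-cohomology of the cone of $p^s$ on $Q=M_\alpha/M_{\alpha'}$. Filter $Q$ by changing one coordinate of $\alpha$ at a time. It is then enough to show that $p^{1/q}$ kills $H^*(\Sigma_0,Q)$ when $\alpha$ and $\alpha'$ differ only in the $j$-th coordinate. By closeness, the interval $(\alpha_j,\alpha'_j]$ does not meet $q^{-1}\mathbb Z$.

If $j\le r$, then $T_j^{1/q}$ kills $Q$, and $T_j^{1/q}$ divides $p^{1/q}$.

If $j>r$, decompose $Q=\bigoplus Q_w$ according to the exponent $w\in(\alpha_j,\alpha_j']$ of $T_j$. A generator $\gamma$ of the factor of $\Sigma_0$ corresponding to $T_j$ acts on $Q_w$ by a root of unity $\zeta$ of order greater than $q$. As $\Sigma_0$ is abelian, $\gamma$ acts trivially on cohomology. So $\zeta-1$ kills $H^*(\Sigma_0,Q_w)$, and $\zeta-1$ divides $p^{1/q}$. This proves the claim.

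Take $Z=X$ and $i=n-1$. A class in $H(N',s)$ that dies in $H(N,s)$ is killed by $p^{C/q}$ after pullback to $X\otimes_V\overline V$, hence also after pullback to $X^+$. Apply Proposition 3.3(2). ∎

### A lemma on Galois cohomology

We use the following elementary remark repeatedly. Fix a Serre class of modules and a scalar $\rho$. The condition "$\rho^cM$ lies in the class" passes to subquotients, and the exponents $c$ add in extensions.

**Lemma 4.3.** *Let $F$ be a finite extension of $V[1/p]$, with uniformizer $\pi_F$, such that $F_\infty=F(\mu_{p^\infty})$ is a totally ramified $\mathbb Z_p$-extension. For $a\ge1$, the $\mathcal O_F$-module $\pi_F^{b_a}H^a(\mathrm{Gal}_F,\overline{\mathfrak m})$ is Artinian, where $b_a$ depends only on $a$.*

*Proof.* The element $\pi_F$ kills $\overline V/\overline{\mathfrak m}$. By Tate [Ta, §3.2, Proposition 9], it is the trace of an integer from every finite extension of $F_\infty$. So it kills $H^i(\mathrm{Gal}_{F_\infty},\overline V)$ for $i>0$. It therefore suffices to treat $H^a(\Gamma,\mathcal O_{F_\infty})$, where $\Gamma=\mathrm{Gal}(F_\infty/F)$ has topological generator $\gamma$.

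For $a\ge2$ this group equals $H^{a-1}(\Gamma,F_\infty/\mathcal O_{F_\infty})$. It vanishes for $a\ge3$. For $a=2$ it is a quotient of $F/\mathcal O_F$, because $F_\infty=F+(\gamma-1)F_\infty$.

For $a=1$, let $F_j$ be the layer of degree $p^j$, with uniformizer $\pi_j$. Put $i(\mu)=v_{F_j}(\gamma^\mu\pi_j/\pi_j-1)$. Sen [Sen, Theorem 2] proved that
$$H^1(F_j/F,\mathcal O_{F_j})\cong\bigoplus_{\mu=1}^{p^j-1}\mathcal O_F/\pi_F^{\lfloor(\mu+i(\mu))/p^j\rfloor}.$$
Let $e_F=v_F(p)$. If $v_p(\mu)=l$, then $i(\mu)$ is the ramification break of $F_{l+1}/F_l$. Hence $i(\mu)\le e_Fp^{l+1}/(p-1)\le2e_Fp^l$ [Ser, Chapter IV].

So at most $2e_F$ indices $\mu$ satisfy $i(\mu)>p^j$, and $\pi_F$ kills all the other summands. Thus $\pi_FH^1(\Gamma,\mathcal O_{F_\infty})$ is an increasing union of torsion modules with at most $2e_F$ generators. Its socle is finite-dimensional, so it is Artinian. ∎

### Proof of Proposition 4.2

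Let $V'$ be a finite extension of $V$ and $\rho\in V'$ a nonzero nonunit. Call a module $M$ *$c$-finite* if $\rho^cM$ is finitely generated. We prove the following claim.

*For every proper scheme $Z$ over $X\otimes_VV'$, the $V'$-module $H^i(Z,\mathcal F_{N,1})$ is $c_i$-finite, where $c_i\ge1$ depends only on $i$.*

By $(*)$ it suffices to treat $Y$ as in (J). Formula (4.1) commutes with localization in $S$. So the groups $H^i(S,\mathcal F_{N,1})$ form quasi-coherent sheaves on $Y$. By the Leray spectral sequence and finiteness of coherent cohomology, it suffices to show that the $S$-module $H^i(\Sigma,M_\alpha/p)$ is $c$-finite, with $c$ depending only on $i$.

Choose $q>1$ such that $q\alpha$ is integral and $\zeta_q-1$ divides $\rho$. Write $M_\alpha=M'\oplus M''$, where $M'$ collects the characters of $\Sigma_0$ of order dividing $q$ and $M''$ collects the others. Both summands are $\Sigma$-stable. As in the previous proof, $\rho$ kills $H^*(\Sigma_0,M''/p)$. Hence $\rho^{i+1}$ kills $H^i(\Sigma,M''/p)$.

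Put $F=V_1[1/p](\varpi^{1/q},\mu_{q'})$, with $q'\ge q$ so large that Lemma 4.3 applies. Let $S_q\subset S_\infty$ be the finite $S$-algebra generated by $\mathcal O_F$ and the $T_j^{1/q}$. The monomial basis shows that
$$M'/p=E\otimes_{\mathcal O_F}\overline{\mathfrak m},\qquad\text{where } E=\bigl(T^\alpha(T_{r+1}\cdots T_u)^{1/q}S_q\bigr)/p.$$
The $S$-module $E$ is finitely generated.

The open normal subgroup $\Sigma'\subset\Sigma$ fixing $S_q$ is an extension of $\mathrm{Gal}_F$ by $q\Sigma_0$. It acts on $M'/p$ only through $\overline{\mathfrak m}$. Since $\mu_p\subset F$, each $H^l(q\Sigma_0,M'/p)$ is a finite sum of copies of the $\mathrm{Gal}_F$-module $E\otimes\overline{\mathfrak m}$.

The cochain complex of $\overline{\mathfrak m}$ is flat over $\mathcal O_F$, so there are $S$-linear exact sequences
$$0\to E\otimes H^a(\mathrm{Gal}_F,\overline{\mathfrak m})\to H^a(\mathrm{Gal}_F,E\otimes\overline{\mathfrak m})\to\operatorname{Tor}_1^{\mathcal O_F}\bigl(E,H^{a+1}(\mathrm{Gal}_F,\overline{\mathfrak m})\bigr)\to0.$$

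An Artinian $\mathcal O_F$-module is a finite sum of cyclic modules and copies of $F/\mathcal O_F$. Its tensor product and $\operatorname{Tor}_1$ with $E$ are therefore finitely generated over $S$. Also $H^0(\mathrm{Gal}_F,\overline{\mathfrak m})=\pi_F\mathcal O_F$, and $\pi_F$ divides $\rho$. By Lemma 4.3, the middle term is $c$-finite with $c$ depending only on $a$.

Now apply Hochschild–Serre, first to $q\Sigma_0\subset\Sigma'$ and then to $\Sigma'\subset\Sigma$. Cohomology of a finite group preserves $c$-finiteness, so the claim follows.

Finally, choose $V'$ and $\rho$ with $\rho^{c_n}=p^{1-\sigma}$. The map $H(N,1)\to H^+(N,1)$ factors through $H^n(X\otimes_VV',\mathcal F_{N,1})$. By the claim, the submodule $p^{1-\sigma}H(N,1)\subset H^+(N,1)$ has finite length over $V$. By Proposition 3.3(2), it is isomorphic to the image of $H(N,1)$ in $H(N,\sigma)$. ∎

## 5. Jumps of cohomology classes

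Let $A$ and $D\ge0$ be Cartier boundary divisors such that $A$ and $A-D$ are globally generated and $2A-D$ is ample. Fix an integer $b>0$ and put $L=bA$. Then $L-tD=(b-t)A+t(A-D)$ is ample for $0<t<b$.

Consider the Artinian $V$-module
$$\mathcal H=H^{n+1}_{(p)}\bigl(R\Gamma(X,\mathcal O(-L))\bigr)=H^n(X,\mathcal O(-L))\otimes_V\bigl(V[1/p]/V\bigr).$$
For an effective ℚ-Cartier divisor $B$, put
$$\mathcal K(B)=\ker\Bigl(\mathcal H\to H^{n+1}_{(p)}\bigl(R\Gamma(X^+,\mathcal O(-L+B))\bigr)\Bigr).$$
For real $t\in[0,b)$, put
$$\mathcal K_t=\bigcap_{t'>t,\ \epsilon>0}\mathcal K(t'D+\epsilon G),$$
where $t'$ and $\epsilon$ are rational. These modules increase with $t$, and $\mathcal K_t=\bigcap_{t'>t}\mathcal K_{t'}$. For rational $t$ we have $\mathcal K_t=\bigcap_\epsilon\mathcal K(tD+\epsilon G)$, because $D$ is supported on $G$.

**Theorem 5.1.** *There are rational numbers $0=a_0<\dots<a_l=b$ such that $\mathcal K_t$ is constant on each $[a_i,a_{i+1})$.*

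In the proof, all coefficients of divisors are chosen in $\Lambda$. We begin with two observations.

First, let $\theta\in H^n(X,\mathcal O(-L))$, let $s\ge1$ be an integer, and let $t\in\Lambda\cap(0,b)$. By (V), for ample $N$ the group $H^n(X^+,\mathcal O(-N)/p^s)$ is the $p^s$-torsion of $H^{n+1}_{(p)}(R\Gamma(X^+,\mathcal O(-N)))$. So (3.3) and Proposition 3.3 give
$$\theta/p^s\in\mathcal K_t\iff\theta\text{ dies in }H(L-tD-\epsilon G,s)\text{ for all small }\epsilon>0.\tag{5.1}$$
If this fails, then $\theta$ survives for all sufficiently small $\epsilon$.

Second, take $C$ and $\mathcal V$ from Proposition 4.1. Let $m\geq1$ be a common multiple of the nonzero integers $v(D)$, $v\in\mathcal V$. A *$q$-interval* is a connected component of $\mathbb R\setminus\frac1{mq}\mathbb Z$.

**(5.2)** *Let $t'$ lie in a $q$-interval $J$, and let $\epsilon'>0$ be small enough in terms of $t'$ and $q$. Let $M$ be a boundary divisor with $qM$ Cartier. Then for all $t\le t'$ in $J$ and all $0<\epsilon\le\epsilon'$, the divisors*
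$$M-t'D-\epsilon'G\ \le\ M-tD-\epsilon G$$
*are $q$-close.*

Indeed, if $v(D)\neq0$, then $qtv(D)$ stays strictly between two consecutive integers for $t\in J$. We only need $qt'v(D)+q\epsilon'v(G)$ to stay below the upper one. If $v(D)=0$, we only need $q\epsilon'v(G)<1$.

### Discreteness

Let $J\subset(0,b)$ be a $1$-interval with left endpoint $a$, and let $t\le t'$ lie in $J\cap\Lambda$. Write an element of $\mathcal K_{t'}$ as $\theta/p^s$ with $s>C$. By (5.1), (5.2) and Proposition 4.1, we have $\theta/p^{s-C}\in\mathcal K_t$.

Letting $t$ decrease to $a$ gives $p^C\mathcal K_{t'}\subset\mathcal K_a$. So the modules $\mathcal K_t/\mathcal K_a$, for $t\in J$, form a chain in $(\mathcal H/\mathcal K_a)[p^C]$. This module has finite length.

Hence $\mathcal K_t$ takes finitely many values on $[0,b)$. Together with $\mathcal K_t=\bigcap_{t'>t}\mathcal K_{t'}$, this proves the theorem with real numbers $a_i$.

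### Rationality

Suppose that $\mathcal K_t$ jumps at an irrational $c\in(0,b)$. By discreteness, there is a class $\theta/p^s$, with $s\ge1$ an integer, that lies in $\mathcal K_t$ exactly when $t\ge c$.

**Step 1: a module of bounded length.** Fix a power $q_0$ of $p$ with $C/q_0\le p^{-2}$, and put $\sigma=p^{-1}+p^{-2}<1$. Choose an integer $r>n+1$ such that
$$(r-n-1)(2A-D)-xD-yG\quad\text{is ample for all }x,y\in[0,1].$$
Put
$$N(t,\epsilon)=r(2A-D)-\tfrac1p\Pi-tD-\epsilon G.$$

As $q$ runs over the powers of $p$, the fractional parts $\{qc\}$ are irrational and pairwise distinct. So infinitely many of them lie in a single $q_0$-interval $J\subset(0,1)$.

Fix $t^*\in J\cap\Lambda$, and fix $\epsilon^*\le1$ small enough for (5.2). By Proposition 4.2, the image of
$$H(N(t^*,\epsilon^*),1)\to H(N(t^*,\epsilon^*),\sigma)$$
has finite length $\ell$.

Let $t\le t^*$ lie in $J$, and let $0<\epsilon\le\epsilon^*$. By Proposition 4.1, a class in $H(N(t,\epsilon),1)$ that dies in $H(N(t^*,\epsilon^*),\sigma)$ also dies in $H(N(t,\epsilon),1/p)$. Therefore
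$$E(t,\epsilon):=\operatorname{im}\bigl(H(N(t,\epsilon),1)\to H(N(t,\epsilon),1/p)\bigr)\quad\text{has length at most }\ell.\tag{5.3}$$

**Step 2: choosing $\ell+1$ Frobenius levels.** Choose powers $q_1,\dots,q_{\ell+1}$ of $p$ and numbers $u_0,\dots,u_{\ell+1}\in J\cap\Lambda$ with $u_0\le t^*$ and
$$u_0<\{q_1c\}<u_1<\{q_2c\}<\dots<\{q_{\ell+1}c\}<u_{\ell+1}.$$
Put $n_i=\lfloor q_ic\rfloor$. Since $0<c<b$, we may take the $q_i$ so large that $n_i\ge r$ and $q_ib-n_i\ge r$. Put
$$N_i(u)=L-\frac{n_i+u}{q_i}D-\frac{\epsilon}{q_i}G.$$

The numbers $(n_i+u)/q_i$, for $u\in J$, fill one $q_0q_i$-interval. By (5.1) and (5.2), we can fix $\epsilon\le\epsilon^*$ so small that the following hold for every $i$:

- all the divisors $N_i(u_j)$ are ample;
- the divisors $N_i(u_i)\le N_i(u_0)$ are $q_0q_i$-close;
- $\theta$ survives in $H(N_i(u_{i-1}),s)$ and dies in $H(N_i(u_i),s)$.

**Step 3: applying Frobenius.** Put $s_i=s-1/(pq_i)>0$. Since $C/(q_0q_i)\le1/(pq_i)$, Proposition 4.1 shows that $\theta$ dies in $H(N_i(u_0),s_i)$. For $N=N_i(u_0)$, consider the exact sequence
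$$0\to\mathcal F_{N+s_i\Pi,\,1/q_i}\to\mathcal F_{N,\,s_i+1/q_i}\to\mathcal F_{N,\,s_i}\to0.$$
It shows that the image of $\theta$ in $H(N,s_i+1/q_i)$ comes from a class
$$\eta_i\in H\bigl(N_i(u_0)+s_i\Pi,\ 1/q_i\bigr).$$

For each $j$, the map
$$H\bigl(N_i(u_j)+s_i\Pi,\ 1/(pq_i)\bigr)\to H(N_i(u_j),s)$$
is injective, because $H^{n-1}(X,\mathcal F_{N_i(u_j),s_i})=0$. It sends the image of $\eta_i$ to the image of $\theta$. So $\eta_i$ survives in the source for $j=i-1$ and dies there for $j=i$.

Now apply the Frobenius isomorphism (3.2) with $q=q_i$. We have
$$q_i\bigl(N_i(u)+s_i\Pi\bigr)=N(u,\epsilon)+B_i+q_is\,\Pi,$$
where
$$B_i=(q_ib-n_i-r)A+(n_i-r)(A-D).$$
Dividing by $p^{q_is}$ removes the principal divisor $q_is\,\Pi$. We obtain a class in $H(N(u_0,\epsilon)+B_i,1)$. Its image in $H(N(u_j,\epsilon)+B_i,1/p)$ is nonzero for $j=i-1$ and zero for $j=i$.

**Step 4: bounding the degree.** The divisor $B_i$ is a sum of copies of $A$ and $A-D$. Remove them one at a time, by multiplying the class by sections of these divisors. By Lemma 3.4 and the choice of $r$, the sections can be chosen so that the image for $j=i-1$ stays nonzero. The image for $j=i$ stays zero.

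We arrive at a class $\xi_i\in E(u_0,\epsilon)$ that lies in $E_i$ but not in $E_{i-1}$, where
$$E_j=\ker\bigl(E(u_0,\epsilon)\to H(N(u_j,\epsilon),1/p)\bigr).$$
Thus $E_0\subsetneq E_1\subsetneq\dots\subsetneq E_{\ell+1}$, contradicting (5.3). This proves Theorem 5.1. ∎

## 6. Test ideals

Write $\tau(\omega_X,B,\mathfrak a^t)=\tau(\mathcal O_X,B-K_X,\mathfrak a^t)$. We use the following facts from [B+2, Theorem B, with the definition before it and the remark on test elements after it].

**(T1)** Let $G_1$ be an effective Cartier divisor whose support contains the special fibre, $\operatorname{Supp}\Delta$, the zero set of $\mathfrak a$ and the singular locus. Given $t$, for small $\epsilon>0$ and all sufficiently large alterations $\nu:Y\to X$ with $\mathfrak a\mathcal O_Y=\mathcal O_Y(-M)$,
$$\tau(\mathcal O_X,\Delta,\mathfrak a^t)=\operatorname{Tr}\,\nu_*\mathcal O_Y\bigl(K_Y-\nu^*(K_X+\Delta+\epsilon G_1)-tM\bigr).$$

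**(T2)** Test ideals commute with restriction to open subsets. They are unchanged when a sufficiently small multiple of an effective Cartier divisor is added to $\Delta$. For a finite surjection of normal schemes, the trace maps the test ideal of the crepant pullback onto the test ideal. Finally,
$$\tau(\mathcal O_X,\Delta,(\mathfrak a+\mathfrak b)^t)=\sum_{t'+t''=t}\tau(\mathcal O_X,\Delta,\mathfrak a^{t'}\mathfrak b^{t''}).$$

**(T3)** Let $X$ be projective of dimension $n+1$, $A_0$ very ample, and $B\ge0$ a ℚ-Cartier divisor with $(b-n)A_0-B$ ample. Then $\tau(\omega_X,B)\otimes\mathcal O(bA_0)$ is generated by sections lying in $\mathbf B^0(X,B;\omega_X(bA_0))$.

**(T4)** Let $S$ be the completed local ring at a point of the special fibre. Then $\tau(\mathcal O_X,\Delta)S$ is the BCM test ideal $\tau_{\mathcal B}(S,\Delta)$ for all sufficiently large perfectoid big Cohen–Macaulay $S^+$-algebras $\mathcal B$.

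In (T3), $\mathbf B^0(X,B;\omega_X(L))\subset H^0(X,\omega_X(L))$ is the intersection, over all alterations $\nu:Y\to X$, of the trace images of $H^0(Y,\mathcal O_Y(K_Y+\lceil\nu^*(L-B)\rceil))$. It is invariant under proper birational pullback. Under Matlis duality it is the annihilator of $\mathcal K(B)$. See [B+1, §4] and [HLS, §3].

### Proof of Theorem A

By (T2), we may assume that $X$ is affine and that a multiple of $K_X+\Delta$ is principal. Passing to a finite normal cover, we may assume that $K_X+\Delta$ itself is principal. By (T1), it then suffices to treat $\tau(\omega_X,\mathfrak a^t)$. After taking a normal compactification and extending $\mathfrak a$, we may assume that $X$ is projective, of dimension $n+1$.

Choose a very ample divisor $A_0$ such that $\mathfrak a\otimes\mathcal O(A_0)$ is globally generated. Then $\mathfrak a=\sum_j\mathcal O(-D_j)$ for finitely many $D_j\in|A_0|$.

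Let $\mu:\widetilde X\to X$ be the normalized blowup of $\mathfrak a$. Write $\mathfrak a\mathcal O_{\widetilde X}=\mathcal O(-D)$ and $A=\mu^*A_0$. Then $A$ and $A-D$ are globally generated. Together they define a finite map to a product of projective spaces, so $2A-D$ is ample. Choose $G$ on $\widetilde X$ as in §3, containing the supports of $A$, $D$ and $\mu^*G_1$.

Fix $T>0$ and an integer $b>T+n$, and put $L=bA$. For rational $t\in[0,T]$ put
$$W_t=\bigcup_{\epsilon>0}\mathbf B^0\bigl(\widetilde X,tD+\epsilon G;\omega_{\widetilde X}(L)\bigr)\subset H^0(X,\omega_X(bA_0)).$$
This is the annihilator of the module $\mathcal K_t$ attached to $\widetilde X$ in §5. We claim that $W_t$ generates $\tau(\omega_X,\mathfrak a^t)\otimes\mathcal O(bA_0)$.

By (T1), every element of $W_t$ is a section of this sheaf. For the converse, choose an effective Cartier divisor $G_2$ on $X$ with $\mu^*G_2\ge G$. By (T2), $\tau(\omega_X,\mathfrak a^t)$ is a sum of modules $\tau(\omega_X,B)$, where
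$$B=\sum_j\lambda_jD_j+\epsilon G_2,\qquad\sum_j\lambda_j=t,$$
and $\epsilon>0$ is as small as we like. By (T3), each of these modules, twisted by $bA_0$, is generated by sections in $\mathbf B^0(X,B;\omega_X(bA_0))$. These sections lie in $W_t$, because $\mu^*B\ge tD+\epsilon G$. This proves the claim.

Thus $\mathcal K_t$ determines $\tau(\omega_X,\mathfrak a^t)$ for $t\le T$. Since $T$ is arbitrary, Theorem 5.1 finishes the proof. ∎

### Proof of Corollary B

Shrink $X$ so that it is regular and $f$ is a global function. Put $(S,\mathfrak n)=\widehat{\mathcal O}_{X,x}$. By Theorem A, the number
$$c=\sup\{t:\tau(\mathcal O_X,f^t)S=S\}$$
is rational. We show that $\operatorname{ppt}(f)=c$.

Big Cohen–Macaulay algebras over a regular local ring are faithfully flat. So (T4) says that $\tau(\mathcal O_X,f^t)S=S$ if and only if $f^t\notin\mathfrak n\mathcal B$, for sufficiently large $\mathcal B$. In particular $f^t\notin\mathfrak nS^+$ for $t<c$, which gives $\operatorname{ppt}(f)\ge c$.

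Now let $t>c$ lie in $\Lambda$, so that $f^t\in\mathfrak n\mathcal B$. Adjoin compatible $p$-power roots of a suitable regular system of parameters to $S$, inside $S^+$. This gives a tower of finite regular local extensions whose $p$-completed union $P$ is perfectoid [ČS, §3.1]. The algebra $\mathcal B$ is faithfully flat over each member of the tower, so $P/p\to\mathcal B/p$ is faithfully flat.

Consequently the perfectoid ring $Q=\mathcal B\,\widehat\otimes_P\,\widehat{S^+}$ is faithfully flat over $\widehat{S^+}$ modulo $p$. It receives two systems of roots of $f$, one from each factor. They define the same ideal $\bigcup_{u>t}f^uQ$. This is the independence of roots proved after (3.1), applied with $g=f$; that argument did not use that $g$ vanishes on the special fibre.

Hence, for every $u>t$ in $\Lambda$, the element $f^u\in S^+$ lies in $\mathfrak nQ$. By faithful flatness it lies in $\mathfrak nS^+$. So $\operatorname{ppt}(f)\le t$, and letting $t$ decrease to $c$ gives $\operatorname{ppt}(f)=c$. ∎
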